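\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\CL}{\mathcal L}
\newcommand{\CU}{\mathcal U}
\newcommand{\CI}{\mathcal I}
\newcommand{\CJ}{\mathcal J}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fd}{\mathfrak d}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\p}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\dist}{\operatorname{dist}}
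\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\HF}{\operatorname{HF}}
\newcommand{\mass}{\mathbf M}

\begin{document}

\title{Lagrangian Volume under Hofer and Spectral Limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the volume of a closed Lagrangian submanifold, measured in any compatible metric and in any open set, is lower semi-continuous with respect to every Hamiltonian-invariant distance bounded by the Hofer distance. In particular, we prove the conjecture of \c Cineli, Ginzburg and G\"urel on the $\gamma$-distance. For monotone Lagrangians we go further in two directions. First, the volume drops at most linearly in the $\gamma$-distance, and this rate is optimal. Second, a $\gamma$-Cauchy sequence of bounded volume converges in the sense of flat chains mod~2. This gives lower semi-continuity for all Riemannian metrics, compatible or not.
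\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}
A Lagrangian submanifold can grow long thin fingers or fine wrinkles while moving very little in the Hofer distance, and hence in the smaller spectral distance $d_\gamma$. Thus its volume can be increased at almost no cost. The subject of this paper is whether it can also be decreased.

\c Cineli, Ginzburg and G\"urel \cite{CGG} conjectured that it cannot: on a Hamiltonian isotopy class of closed monotone Lagrangians, the volume in a compatible metric should be $d_\gamma$-lower semi-continuous. They proved this when the metric is K\"ahler and its Hamiltonian isometries act transitively on Lagrangian tangent planes \cite[Thm.~1.2]{CGG}, and when the Lagrangian is a torus \cite[Thm.~1.3]{CGG}. They also expected the same to hold for the volume inside an arbitrary open set. The general case is still listed as a conjecture in the recent survey \cite[Sect.~4.3]{CGGM}. In a different direction, Chass\'e \cite{Cha} showed that under bounds of curvature type, Hofer or spectral convergence implies Hausdorff convergence.

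Here we prove the conjecture together with its local version. Neither monotonicity nor any special feature of $d_\gamma$ is needed: the only hard input is that the distance is non-degenerate. In the monotone case we also find the optimal rate, and we show that a volume bound turns spectral convergence into convergence of cycles.

From \cite{CGG:Entropy,CGG} we take the idea of testing a Lagrangian against a family of other Lagrangians, a tomograph, and applying a Crofton formula. The argument in \cite{CGG} counts long bars in Floer barcodes. We instead differentiate the distance to a test Lagrangian $K_t$. We arrange that $K_t$ moves only along a small disk transverse to $L$, and that it recedes from $L$ at essentially the largest possible speed. Then, on average, it recedes equally fast from any $L'$ close to $L$, which is possible only if $L'$ meets the moving disk. The first variation estimate behind this rests on altering a Hamiltonian by functions that vanish on a Lagrangian, a device familiar from work of Chekanov \cite{Ch} and Usher \cite{Us}. For convergence of cycles we do use barcodes, through the results of Usher--Zhang \cite{UZ} and Kislev--Shelukhin \cite{KS} and Fukaya's trick \cite{Fu}. As in White's work \cite{Wh}, we recognize a flat chain by its zero-dimensional slices.

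\subsection{Main results}\label{sec:results}
Let $(M^{2n},\omega)$ be a connected symplectic manifold without boundary. Let $\CL$ be the orbit of a closed connected Lagrangian submanifold under compactly supported Hamiltonian diffeomorphisms. The Hofer pseudo-distance $d_H(L,L')$ is the infimum of $\int_0^1\osc H_t\,dt$ over Hamiltonians whose time-one map takes $L$ to $L'$. We call a pseudo-distance $d$ on $\CL$ \emph{admissible} if it is invariant under Hamiltonian diffeomorphisms and $d\leq d_H$. Given a Riemannian metric on $M$ and an open set $U\subset M$, put $\vol_U(L)=\vol(L\cap U)$.

\begin{Theorem}\label{thm:general}
Let $d$ be a non-degenerate admissible distance on $\CL$. For every Riemannian metric compatible with $\omega$ and every open set $U\subset M$, the function $\vol_U$ is $d$-lower semi-continuous on $\CL$.
\end{Theorem}

By the \emph{monotone setting} we mean that of \cite{CGG}. The manifold $M$ is monotone, and it is closed or satisfies the conditions at infinity from \cite[Rmk.~2.1]{CGG}. The Lagrangians in $\CL$ are monotone, with minimal Maslov number at least 2. The symbol $d_\gamma$ stands for the ambient spectral distance or, for wide Lagrangians, for the interior one.

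The Hofer and spectral distances are admissible. The former is non-degenerate when $M$ is geometrically bounded \cite{Ch}. The latter is non-degenerate in cases (ii) and (iii) below; see \cite[Sect.~1.1]{KS} and \cite[Sect.~1.2]{CGG}. Hence we have the following.

\begin{Corollary}\label{cor:conj}
For every compatible metric and every open set $U$, the function $\vol_U$ is lower semi-continuous with respect to
\begin{itemize}
\item[(i)] $d_H$, when $M$ is geometrically bounded and $\CL$ is arbitrary;
\item[(ii)] the ambient spectral distance, when $M$ is closed and monotone or symplectically aspherical, and $\CL$ is arbitrary;
\item[(iii)] $d_\gamma$, in the monotone setting.
\end{itemize}
\end{Corollary}

Case (iii) with $U=M$ is the conjecture from \cite{CGG}. Our next result makes it quantitative.

\begin{Theorem}\label{thm:linear}
In the monotone setting, fix a compatible metric, $L\in\CL$ and an open set $U\supset L$. There is a constant $C$ such that
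$$
\vol(L'\cap U)\geq \vol(L)-C\,d_\gamma(L,L')\quad\text{for all } L'\in\CL.
$$
\end{Theorem}

Theorems \ref{thm:general} and \ref{thm:linear} are proved in Sections \ref{sec:tom} and \ref{sec:cal}.

\begin{Remark}
The error term cannot be replaced by $o(d_\gamma(L,L'))$ unless $L$ is Hamiltonian stationary. Indeed, if $L$ is not stationary, then the flow of some function $H$ decreases its volume at a positive initial rate, while $d_\gamma(L,\varphi_H^tL)\leq t\osc H$.
\end{Remark}

For metrics unrelated to $\omega$, the normal spaces to $L$ need not be Lagrangian, and the proof of Theorem \ref{thm:general} breaks down. We treat such metrics by proving a stronger statement of a different kind. Flat convergence is recalled in Section \ref{sec:gmt}.

\begin{Theorem}\label{thm:flat}
In the monotone setting, let $L_k$ be a $d_\gamma$-Cauchy sequence in $\CL$. Let $U$ be an open set such that $\sup_k\vol_U(L_k)<\infty$ for some Riemannian metric. Then $L_k$ converges in $U$, in the flat topology, to a rectifiable cycle mod~2. Equivalent Cauchy sequences with such a bound have the same limit. In particular, if $d_\gamma(L_k,L)\to0$ for some $L\in\CL$, then the limit is $L\cap U$.
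\end{Theorem}

This theorem and its two corollaries are proved in Section \ref{sec:flat}.

\begin{Corollary}\label{cor:any}
In the monotone setting, $\vol_U$ is $d_\gamma$-lower semi-continuous for every Riemannian metric on $M$ and every open set $U$.
\end{Corollary}

\begin{Example}
The volume bound in Theorem \ref{thm:flat} cannot be dropped. The graphs of $\cos(k\xi)\,d\xi$ in $T^*S^1$ converge to the zero section in the Hofer distance, but not in the flat topology.
\end{Example}

Let $\hat\CL$ be the Humili\`ere completion of $(\CL,d_\gamma)$; see \cite{Hu}. By Corollary \ref{cor:any}, the formula $\vol(\hat L)=\liminf_{L\to\hat L}\vol(L)$ defines a lower semi-continuous extension of the volume to $\hat\CL$. Following Viterbo \cite{Vi}, a point lies in the \emph{$\gamma$-support} of $\hat L$ if each of its neighborhoods supports a Hamiltonian isotopy that moves $\hat L$.

\begin{Corollary}\label{cor:compl}
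In the monotone setting, every $\hat L\in\hat\CL$ of finite volume determines a rectifiable cycle $E(\hat L)$ mod~2 of mass at most $\vol(\hat L)$. The map $E$ commutes with Hamiltonian diffeomorphisms, $E(L)=L$ for $L\in\CL$, and the support of $E(\hat L)$ lies in the $\gamma$-support of $\hat L$.
\end{Corollary}

We do not address the linear estimate for non-compatible metrics, or Theorems \ref{thm:linear} and \ref{thm:flat} outside the monotone setting.

\section{Preliminaries}

\subsection{Notation and conventions}\label{sec:conv}
All Hamiltonians are smooth and compactly supported. In cotangent coordinates $(\xi,y)$, Hamilton's equations read $\dot\xi=-\p_yH$, $\dot y=\p_\xi H$. We write $\Gamma_f$ for the graph of $df$. If the isotopy generated by $H_t$ carries $\Gamma_{f_0}$ through graphs, then these are $\Gamma_{f_t}$, where $\dot f_t$ is the restriction of $H_t$ to $\Gamma_{f_t}$.

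We often use two elementary facts. A Hamiltonian which is constant on a closed Lagrangian $L$ generates an isotopy preserving $L$. A diffeomorphism of $L$ isotopic to the identity extends to a Hamiltonian diffeomorphism of $M$ which, near $L$, is its cotangent lift in a given Weinstein neighborhood.

An $n$-density is a function of $n$-tuples of tangent vectors at a point which is multiplied by $|\det A|$ when the tuple is transformed by a matrix $A$. Densities can be pulled back, and integrated over $n$-dimensional submanifolds. We denote by $\fg$ the $n$-density of the Riemannian metric. For any $n$-density $\fd$, the ratio $\fd/\fg$ is a function on the bundle of tangent $n$-planes.

\subsection{Input from Floer theory}\label{sec:floer}
Here we work in the monotone setting. This material is not used in the proof of Theorem \ref{thm:general}.

Let $\Lambda$ be the universal Novikov field over $\F_2$, with variable $T$, valuation $\val$ and valuation ring $\Lambda_0$. For transverse $L,K\in\CL$, the Floer complex is the $\Lambda$-vector space with basis $L\cap K$. The entry $\p_{p'p}$ of its differential counts rigid holomorphic strips $u$ from $p$ to $p'$ with weights $T^{\omega(u)}$. Let $\nu$ be the rank of $\p$ and set $h=\dim_\Lambda\HF(L)$, which depends only on $\CL$. Then $|L\cap K|=2\nu+h$.

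Let $\beta_1\geq\dots\geq\beta_\nu>0$ be the lengths of the finite bars, and set $\beta_l=0$ for $l>\nu$. By the singular value decomposition of \cite{UZ}, the elementary divisors of $\p$ over $\Lambda_0$ are $T^{\beta_1},\dots,T^{\beta_\nu}$. Equivalently, for $0\leq i\leq\nu$,
\begin{equation}\label{eq:minors}
\sum_{l>i}\beta_l=\min\big\{\val\det\p_{\CI\CJ}\ \big|\ \CI,\CJ\subset L\cap K,\ |\CI|=|\CJ|=\nu-i\big\}.
\end{equation}
The numbers $\beta_l(L,K)$ do not depend on the regular family of $\omega$-tame almost complex structures, and they do not change when one Hamiltonian diffeomorphism is applied to both $L$ and $K$. Moreover,
\begin{equation}\label{eq:stab}
|\beta_l(L,K)-\beta_l(L',K)|\leq\min\big\{d_H(L,L'),\,2d_\gamma(L,L')\big\},
\end{equation}
and similarly in the second argument. The first bound is the usual Hofer stability of barcodes \cite{UZ}. The second is due to Kislev and Shelukhin \cite{KS}, and we use it in the form \cite[(2.1)]{CGG}. By continuity, the functions $\beta_l$ extend to all pairs, and \eqref{eq:stab} persists.

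The next lemma is an instance of Fukaya's trick \cite{Fu}.

\begin{Lemma}\label{lem:trick}
Let $L,K\in\CL$ be transverse, and let $H_1,\dots,H_m$ be functions whose differentials vanish at all points of $L\cap K$. For $s\in\R^m$, let $K_s$ be the image of $K$ under the time-one map of $H^s=\sum s_jH_j$. For small $s$ we have $L\cap K_s=L\cap K$, and the bar lengths of $(L,K_s)$ are those of the matrix
$$
\big(T^{\pm(H^s(p)-H^s(p'))}\,\p_{p'p}\big),
$$
where the sign depends only on conventions.
\end{Lemma}

\begin{proof}
The points of $L\cap K$ are fixed by the flows, and by transversality no new intersections appear for small $s$. Isotopy extension for a transverse pair gives a smooth family of compactly supported diffeomorphisms $\theta_s$ with $\theta_0=\mathrm{id}$, $\theta_s(L)=L$ and $\theta_s(K)=K_s$.

Let $J$ be a regular family of compatible almost complex structures for $(L,K)$. For small $s$, the family $(\theta_s)_*J$ is $\omega$-tame and regular for $(L,K_s)$, and $u\mapsto\theta_s\circ u$ identifies the moduli spaces of strips. By Stokes' theorem, $\omega(\theta_s\circ u)-\omega(u)$ is the area swept by the boundary of $u$ under $\theta_{\sigma s}$, $0\leq\sigma\leq1$. The boundary arc on $L$ stays in $L$ and sweeps no area. The other arc moves with the Hamiltonian vector field of $H^s$, up to vectors tangent to $K_{\sigma s}$. It therefore sweeps the area $\pm(H^s(p)-H^s(p'))$.
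\end{proof}

\begin{Lemma}\label{lem:disjoint}
For $i=0$, the minimum in \eqref{eq:minors} is attained at a pair of disjoint sets $\CI$, $\CJ$.
\end{Lemma}

\begin{proof}
Write $\p=AB$, where $A$ has $\nu$ columns, $B$ has $\nu$ rows, and both have rank $\nu$. Then $\p^2=0$ gives $BA=0$. Also $\det\p_{\CI\CJ}=\det A_\CI\det B^\CJ$, where $A_\CI$ consists of the rows indexed by $\CI$, and $B^\CJ$ of the columns indexed by $\CJ$.

Choose $\CI$ minimizing $\val\det A_\CI$, and replace $(A,B)$ by $(AA_\CI^{-1},A_\CI B)$. Now $A_\CI$ is the identity, and all entries of $A$ lie in $\Lambda_0$ by Cramer's rule. The relation $BA=0$ expresses each column of $B$ indexed by $\CI$ as a $\Lambda_0$-linear combination of the columns not indexed by $\CI$. By multilinearity, $\val\det B^\CJ$ attains its minimum at some $\CJ$ disjoint from $\CI$.
\end{proof}

\subsection{Input from geometric measure theory}\label{sec:gmt}
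A rectifiable $n$-chain mod~2 in $U$ is a countably $n$-rectifiable set $E\subset U$ of locally finite $n$-dimensional Hausdorff measure, taken up to null sets. Its mass $\mass(E)$ is that measure, and addition is the symmetric difference. A sequence $E_k$ \emph{converges to $E$ in $U$ in the flat topology} if the following holds for every open $W\Subset U$: there are rectifiable chains $A_k$ and $A'_k$, of dimensions $n$ and $n+1$, such that
$$
E_k+E=A_k+\p A'_k\ \text{ in } W\quad\text{and}\quad\mass(A_k)+\mass(A'_k)\to0 .
$$
This notion does not depend on the metric.

We use the compactness and lower semi-continuity theorems for chains mod~2; see \cite{Fl} and \cite[4.2.26]{Fe}. \emph{A sequence of closed $n$-dimensional submanifolds $L_k$ with $\vol_U(L_k)$ bounded has a subsequence converging in $U$ to a rectifiable cycle mod~2. If $L_k$ converges to $E$ in $U$, then $\mass(E)\leq\liminf\vol_U(L_k)$.}

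A \emph{box} in $U$ consists of a ball $B\subset\R^n$, a number $R>0$, an open interval $I\Subset(0,R)$, and a Darboux chart $(x,y)$ in $U$ whose image contains $\bar B\times\{|y|\leq R\}$. The \emph{parity function} of a chain $E$ in the box is
$$
P_E(x,t)=\big|E\cap(\{x\}\times\{|y|<t\})\big| \bmod 2,\qquad (x,t)\in B\times I.
$$
By the area formula, it is well defined almost everywhere.

\begin{Lemma}\label{lem:slices}
{\rm(i)} If $E_k\to E$ in $U$, then $P_{E_k}\to P_E$ in measure in every box.

{\rm(ii)} If $P_E=P_{E'}$ almost everywhere in every box, then $E=E'$.
\end{Lemma}

\begin{proof}
(i) Restrict the identity $E_k+E=A_k+\p A_k'$ to $B\times\{|y|<t\}$ and push it forward to $B$. The push-forward of an $(n+1)$-chain to $\R^n$ is zero. Hence, for almost all $t$, the set where $P_{E_k}(\cdot,t)\neq P_E(\cdot,t)$ has measure at most a constant times $\mass(A_k)+\mass(A'_k\cap\{|y|=t\})$; the last term is the $n$-dimensional mass of a slice. Now integrate over $t$ and use the coarea inequality.

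(ii) First note that every $n$-plane $P\subset\R^{2n}$ has a Lagrangian complement. Indeed, write $P=S\oplus N$ with $S$ symplectic and $N=\ker\omega|_P$. There is a symplectic splitting $\R^{2n}=S\oplus(N\oplus N^*)\oplus S'$ with $\dim S'=\dim S$. The sum of $N^*$ and the graph of an anti-symplectic isomorphism $S'\to S$ is the required complement.

Suppose that $E+E'\neq0$. This set meets some $n$-dimensional $C^1$-submanifold in a set of positive measure. Near a density point of the latter set, choose Darboux coordinates such that the planes $\{x=\mathrm{const}\}$ are transverse to the submanifold. For a positive measure set of $x$, the slice of $E+E'$ over $x$ is finite and non-empty. For each such $x$ there are a rational point $y_0$ and a short interval $I$ with rational end-points such that the slice has exactly one point in $\{|y-y_0|<t\}$ for all $t\in I$. One choice of $(y_0,I)$ serves a set of $x$ of positive measure. Translating $y_0$ to the origin, we obtain a box in which $P_E\neq P_{E'}$ on a set of positive measure.
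\end{proof}

\section{Tomographs and invariant distances}\label{sec:tom}

Throughout this section $d$ is an admissible pseudo-distance. Fix $L\in\CL$ and a compatible metric. The normal spaces to $L$ are Lagrangian, so we can identify a neighborhood $\CU$ of $L$ with a neighborhood of the zero section in $T^*L$ in such a way that the fibers are orthogonal to $L$. Let $\pi\colon\CU\to L$ be the projection and $\mu$ the Riemannian density on $L$. Let $|y|$ be the norm on covectors induced by the metric on $L$, and set $\CU_r=\{|y|<r\}$.

\subsection{First variation of the distance}
To first order, the distance between two Lagrangians feels a Hamiltonian only at their common points. No transversality is required.

\begin{Lemma}\label{lem:first}
Let $K,L'\in\CL$. Let $\varphi_t$ and $\varphi'_t$ be isotopies starting at the identity and generated by $H_t$ and $H'_t$. If $H_0=H'_0$ on $K\cap L'$, then
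$$
d(L',\varphi_tK)-d(L',\varphi'_tK)=o(t)\quad\text{as } t\to0.
$$
\end{Lemma}

\begin{proof}
Fix $\eps>0$. Multiplying $H_0-H_0'$ by a cut-off function equal to 1 near $K\cap L'$, we obtain a function $R$ such that $|R|\leq\eps$ and $H_0-H_0'-R$ vanishes near $K\cap L'$. Using a partition of unity subordinate to $M\setminus L'$ and $M\setminus K$, write
$$
H_0=H_0'+A+B+R,\qquad A|_{L'}=0,\quad B|_K=0.
$$
The Hamiltonian of the isotopy $\psi_t=\varphi_A^t\varphi'_t\varphi_B^t$ equals $H_0-R$ at $t=0$. Therefore,
$$
d(\varphi_tK,\psi_tK)\leq d_H(\varphi_tK,\psi_tK)\leq2\eps|t|+O(t^2).
$$
On the other hand, $\varphi_A^t$ preserves $L'$ and $\varphi^t_B$ preserves $K$. By invariance, $d(L',\psi_tK)=d(L',\varphi'_tK)$. Since $\eps$ is arbitrary, the lemma follows.
\end{proof}

Fix a point $x_0\in L$ and a function $\chi\colon L\to[0,1]$ supported in a small coordinate ball centered at $x_0$. We require that $\chi=1-\frac12\sum\xi_i^2$ near $x_0$, and that $x_0$ be the only critical point in $\{\chi>0\}$. Let $\hat\chi\colon M\to[0,1]$ be a Hamiltonian equal to $\chi\circ\pi$ near $L$. Set
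$$
\Phi(\tau)=d\big(L,\varphi^\tau_{\hat\chi}L\big),\qquad
\lambda=\limsup_{\tau\to0}\Phi(\tau)/|\tau|\leq1.
$$
For small $\tau$ we have $\Phi(\tau)=d(L,\Gamma_{\tau\chi})$. By invariance, $\Phi$ is even and $|\Phi(\tau)-\Phi(\tau')|\leq\Phi(\tau-\tau')$. Hence $\Phi$ is $\lambda$-Lipschitz. In particular, $\lambda>0$ when $d$ is non-degenerate.

\begin{Lemma}\label{lem:speed}
In the notation of Lemma \ref{lem:first}, assume that $H_0(p)\neq0$ for only finitely many $p\in K\cap L'$. Then
$$
|d(L',\varphi_tK)-d(L',K)|\leq\lambda|t|\sum_{p\in K\cap L'}|H_0(p)|+o(t).
$$
\end{Lemma}

\begin{proof}
Every point $p\in K\cap L'$ with $H_0(p)\neq0$ is isolated in $K\cap L'$. Since $\supp\chi$ can be shrunk and moved by isotopies of $L$, there is a Hamiltonian diffeomorphism $\theta_p$ with
$$
\theta_p(L)=K,\qquad\theta_p(x_0)=p,\qquad\theta_p(\supp\chi)\cap L'=\{p\}.
$$
Let $\varphi'_t$ be the composition, over all such $p$, of the time-$t$ flows of the functions $H_0(p)\,\hat\chi\circ\theta_p^{-1}$. At $t=0$, its Hamiltonian agrees with $H_0$ on $K\cap L'$. By invariance and the triangle inequality,
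$$
d(K,\varphi'_tK)\leq\sum_p\Phi\big(tH_0(p)\big)\leq\lambda|t|\sum_p|H_0(p)|.
$$
It remains to apply Lemma \ref{lem:first}.
\end{proof}

\subsection{Weighted tomographs}
A \emph{weighted tomograph of radius $r$} is a Hamiltonian $G_t\geq0$, $|t|\leq1$, supported in $\CU_r\Subset\CU$ and equal to 1 on $L$. Its isotopy $\varphi_t$ preserves $L$ and $\CU_r$. We obtain a family of Lagrangian disks and a family of retractions onto $L$:
$$
D_{x,t}=\varphi_t(T^*_xL\cap\CU_r),\qquad
\pi_t=\varphi_t\circ\pi\circ\varphi_t^{-1}\colon\CU_r\to L.
$$
Fix an even smooth function $\rho\geq0$ supported in $(-1,1)$ with integral 1, and put $\rho_a(t)=\rho(t/a)/a$. For a smooth function $w\colon L\to[0,1]$, define an $n$-density on $M$ by
$$
\fd_{a,w}=\int\rho_a(t)\,G_t\,\pi_t^*(w\mu)\,dt.
$$
It is supported in $\CU_r$ and restricts to $w\mu$ on $L$. Unlike the tomographs in \cite{CGG}, ours consist of disks, and an intersection point $p$ is counted with the weight $G_t(p)$.

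\begin{Theorem}\label{thm:density}
For every sufficiently small $\tau>0$ there is $r_0>0$ with the following property. For any weighted tomograph of radius $r<r_0$, any sufficiently small $a>0$ and any $w$, there is a constant $C$ such that
$$
\lambda\int_{L'}\fd_{a,w}\geq\Big(\int\rho_a(t)\,\Phi'(\tau+t)\,dt\Big)\int_Lw\mu-C\,d(L,L')
$$
for all $L'\in\CL$.
\end{Theorem}

\begin{proof}
We first complete the disks $D_{x,t}$ to elements of $\CL$. Near $x_0$, the graph $\Gamma_{\tau\chi}$ is $\{y=-\tau\xi\}$. The shear $(\xi,y)\mapsto(\xi+y/\tau,y)$ takes it to the fiber over $x_0$. This shear is generated by $-\sum y_i^2/2\tau$. Cutting off that function, we extend the germ of the shear to a Hamiltonian diffeomorphism preserving $L$. Composing with extensions of diffeomorphisms of $L$, we get for each $x\in L$ a Hamiltonian diffeomorphism $\theta_x$ such that $\theta_x(L)=L$, $\theta_x(x_0)=x$, and
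$$
K_x:=\theta_x(\Gamma_{\tau\chi})
$$
coincides with $T^*_xL$ near $x$. We choose $\theta_x$ smoothly in $x$ over each of finitely many closed balls covering $L$. By compactness, there is $r_0>0$ such that, for all $x$,
$$
K_x\cap V_x=T_x^*L\cap V_x,\quad\text{where}\quad V_x=\{(\xi,y)\mid\dist(\xi,x)<r_0,\ |y|<r_0\}.
$$

Let $G_t$ have radius $r<r_0$. Let $\kappa_x(\xi)$ be a cut-off function, depending smoothly on $x$, which equals 1 when $\dist(\xi,x)\leq r_0/2$ and is supported where $\dist(\xi,x)<r_0$. Let $K_{x,t}\in\CL$ be the image of $K_x$ under the isotopy generated by $\kappa_xG_t$. If $a$ is small, then for all $x$ and $|t|\leq a$,
$$
K_{x,t}=(K_x\setminus D_{x,0})\cup D_{x,t}.
$$
The generating Hamiltonian equals $G_t$ on $D_{x,t}$ and vanishes on the rest of $K_{x,t}$.

Next we show that, for small $a$,
\begin{equation}\label{eq:model}
d(L,K_{x,t})=\Phi(\tau+t)\quad\text{for all } x\in L,\ |t|\leq a.
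\end{equation}
Being a graph is an open condition, so $\theta_x^{-1}(K_{x,t})=\Gamma_{f_t}$, where $f_0=\tau\chi$ and $f_t$ is normalized as in Section \ref{sec:conv}. The critical points of $f_t$ correspond to $K_{x,t}\cap L$ and are of two kinds. At the points of $\{\chi=0\}$ we have $f_t=\dot f_t=0$. There is exactly one other critical point, corresponding to $\varphi_t(x)$. At this point $\dot f_t=1$, and so the critical value is $\tau+t$.

Fix $t$ and consider the functions
$$
\tilde f_s=\frac{\tau+t}{\tau+s}\,f_s,\qquad s\text{ between } 0\text{ and } t.
$$
They join $(\tau+t)\chi$ to $f_t$, and $\p_s\tilde f_s$ vanishes at every critical point of $\tilde f_s$. The graphs $\Gamma_{\tilde f_s}$ are moved by a cut-off of $(\p_s\tilde f_s)\circ\pi$, which thus vanishes on $\Gamma_{\tilde f_s}\cap L$. By Lemma \ref{lem:first}, the function $s\mapsto d(L,\Gamma_{\tilde f_s})$ has zero derivative. This proves \eqref{eq:model}.

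Now take $L'\in\CL$ and set
$$
N(x,t)=\sum_{p\in L'\cap D_{x,t}}G_t(p).
$$
By Sard's theorem, this sum has finitely many non-zero terms for almost all $(x,t)$. Write $(\varphi_t|_L)^*(w\mu)=v(x,t)\mu$. The function $v$ is smooth and non-negative, and $\int_Lv(\cdot,t)\mu=\int_Lw\mu$ for every $t$. The area formula for the maps $\pi\circ\varphi_t^{-1}$, restricted to $L'\cap\CU_r$, gives the Crofton formula
\begin{equation}\label{eq:crofton}
\int_{L'}\fd_{a,w}=\int_L\Big(\int\varrho_x(t)N(x,t)\,dt\Big)\mu(x),\qquad\varrho_x(t):=\rho_a(t)v(x,t).
\end{equation}

The function $u_x(t)=d(L',K_{x,t})$ is Lipschitz. For almost every $x$, Lemma \ref{lem:speed} shows that $u_x'(t)\leq\lambda N(x,t)$ for almost all $t$. By \eqref{eq:model} and the triangle inequality, $|u_x(t)-\Phi(\tau+t)|\leq d(L,L')$. Hence, integrating by parts twice,
\begin{align*}
\lambda\int\varrho_xN(x,t)\,dt&\geq\int\varrho_xu_x'\,dt=-\int\varrho_x'u_x\,dt\\
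&\geq\int\varrho_x\,\Phi'(\tau+t)\,dt-d(L,L')\int|\varrho_x'|\,dt.
\end{align*}
Integrating over $x$ and using \eqref{eq:crofton}, we obtain the theorem with $C=\iint|\varrho_x'|\,dt\,\mu(x)$.
\end{proof}

The second ingredient is a tomograph whose density lies below the metric density everywhere and agrees with it on $L$, in the manner of a calibration.

\begin{Theorem}\label{thm:cal}
For every sufficiently small $r>0$ there is a weighted tomograph of radius $r$ such that $\fd_{a,1}\leq\fg$ for all sufficiently small $a>0$.
\end{Theorem}

The proof is given in Section \ref{sec:cal}.

\begin{proof}[Proof of Theorem \ref{thm:general}]
We prove lower semi-continuity at $L$. Fix $\eta\in(0,1)$. Choose $w$ supported in $L\cap U$ with $\int_Lw\mu\geq\vol_U(L)-\eta$. Since $d$ is non-degenerate, $\lambda>0$. The function $\Phi$ is Lipschitz and $\Phi(0)=0$. By the definition of $\lambda$, there are therefore arbitrarily small $\tau>0$ at which $\Phi$ is differentiable and $\Phi'(\tau)>(1-\eta)\lambda$. Fix such a $\tau$, and let $r_0$ be given by Theorem \ref{thm:density}.

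Take a tomograph from Theorem \ref{thm:cal} whose radius $r<r_0$ is so small that $\pi^{-1}(\supp w)\cap\overline{\CU_r}\subset U$. For small $a$, the density $\fd_{a,w}$ is supported in $U$, and $\fd_{a,w}\leq\fd_{a,1}\leq\fg$. Moreover, by differentiability at $\tau$,
$$
\int\rho_a(t)\Phi'(\tau+t)\,dt=-\int\rho_a'(t)\Phi(\tau+t)\,dt\to\Phi'(\tau)\quad\text{as } a\to0.
$$
Fix a small $a$ for which this integral exceeds $(1-\eta)\lambda$. By Theorem \ref{thm:density},
$$
\vol_U(L')\geq\int_{L'}\fd_{a,w}\geq(1-\eta)\big(\vol_U(L)-\eta\big)-C\lambda^{-1}d(L,L')
$$
for all $L'\in\CL$. Let $d(L,L')\to0$ and then $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
We use the pseudo-distance
$$
d(L_1,L_2)=\sup\big\{|\beta_l(L_1,K)-\beta_l(L_2,K)|\ \big|\ K\in\CL,\ l\geq1\big\}.
$$
By \eqref{eq:stab}, it is admissible and $d\leq2d_\gamma$. We claim that $\Phi(\tau)=|\tau|$ for small $\tau$.

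Take $K\in\CL$ transverse to $L$ with $|L\cap K|>h$, for instance the graph of a small Morse function with many critical points. Then $\nu\geq1$, and by \eqref{eq:minors} the shortest bar $\beta_\nu$ is the least valuation of an entry of $\p$. The reduction of $T^{-\beta_\nu}\p$ modulo the maximal ideal of $\Lambda_0$ is non-zero and has square zero, so it is not diagonal. Hence $\val\p_{p'p}=\beta_\nu$ for some $p\neq p'$. Moving $K$ by a Hamiltonian diffeomorphism preserving $L$, we may assume that $p=x_0$ and that the other points of $L\cap K$ lie outside $\supp\chi$.

Apply Lemma \ref{lem:trick} to the function $\hat\chi$. For small $\tau$ of the appropriate sign, the valuation of the entry $\p_{p'p}$ drops by $|\tau|$. Thus
$$
\beta_\nu(\varphi^\tau_{\hat\chi}L,K)=\beta_\nu(L,\varphi^{-\tau}_{\hat\chi}K)\leq\beta_\nu(L,K)-|\tau|.
$$
Since $\Phi$ is even and $\Phi(\tau)\leq|\tau|$, the claim follows.

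In particular, $\lambda=1$, and $\Phi'=1$ near any small $\tau>0$. Take a tomograph from Theorem \ref{thm:cal} with $r<r_0$ and $\CU_r\subset U$, a small $a$, and $w=1$. Theorem \ref{thm:density} gives
$$
\vol(L'\cap U)\geq\int_{L'}\fd_{a,1}\geq\vol(L)-2C\,d_\gamma(L,L').\qedhere
$$
\end{proof}

\section{Proof of Theorem \ref{thm:cal}}\label{sec:cal}

There are three steps. We first construct the weight at time zero, then extend it to a tomograph, and finally show that averaging over time preserves the required inequality.

Let $\Gr$ be the bundle of tangent $n$-planes over $\overline{\CU_r}$. It is compact and contains the submanifold $\tilde L=\{T_xL\mid x\in L\}$. We measure distances in $\Gr$ by an auxiliary metric.

\subsubsection*{Step 1}
For $z\in\CU$, let $W_z$ be the orthogonal complement of $\ker d\pi_z$. Note that $W_z=T_zL$ for $z\in L$. For an $n$-plane $P\subset T_zM$,
$$
(\pi^*\mu/\fg)(P)=\Delta(z)\cos P,
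$$
where $\Delta(z)$ is the value of the left-hand side at $W_z$, and $\cos P\in[0,1]$ is the Jacobian of the orthogonal projection $P\to W_z$. If $P$ is the graph of a linear map $B\colon W_z\to\ker d\pi_z$, then $\cos P=\det(1+B^*B)^{-1/2}$. Otherwise $\cos P=0$.

The function $\Delta$ is smooth and equals 1 on $L$. Hence there are a fiberwise linear function $\ell$ on $T^*L$ and a constant $C_0>0$ such that
$$
(1+\ell)\Delta\leq1+C_0|y|^2\quad\text{near } L.
$$
Let $r$ be so small that this inequality and $|\ell|<1$ hold on $\overline{\CU_r}$, and $2C_0r^2\leq1$. Choose a smooth function $\zeta\geq0$ supported in $[0,1)$ such that $\zeta(s)\leq1-s$ on $[0,1]$, with equality near 0. Set
$$
Q=\zeta(|y|^2/r^2),\qquad G_0=Q\cdot(1+\ell),\qquad F_0=G_0\,\pi^*\mu/\fg.
$$
Then $F_0(P)\leq(1-|y|^2/2r^2)\cos P$. The right-hand side is less than 1 off $\tilde L$. Along $\tilde L$ it has a maximum which is non-degenerate in the normal coordinates $(y,B)$. Therefore, for some $c>0$,
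\begin{equation}\label{eq:F0}
F_0\leq1-c\,\dist(\cdot,\tilde L)^2\quad\text{on }\Gr.
\end{equation}

\subsubsection*{Step 2}
Let $\psi^t$ be the flow of $Q$ and $\vartheta^t$ the flow of $Q\ell$. Set $\varphi_t=\psi^t\vartheta^t$. Since $\psi^t$ preserves $|y|$, this isotopy is generated by
$$
G_t=Q\cdot(1+\ell\circ\psi^{-t}).
$$
The Hamiltonian $G_t$ is non-negative and supported in $\CU_r$. It equals 1 on $L$, because $\psi^t$ fixes $L$ pointwise. Thus it is a weighted tomograph.

We compute in cotangent coordinates $(\xi,y)$. Below, $O(|y|^2)$ denotes a term which is smooth in $(t,\xi,y)$ and vanishes to second order at $y=0$. Near $L$ we have $Q=1-|y|^2/r^2$. Hence
$$
\psi^{-t}(\xi,y)=\big(\xi-tA(\xi)y,\ y\big)+O(|y|^2)
$$
for a matrix-valued function $A$ independent of $t$. The function $Q\ell-\ell$ vanishes to third order along $L$, so $\vartheta^t$ agrees with the flow of $\ell$ up to $O(|y|^2)$. The latter flow is a cotangent lift and commutes with $\pi$. It follows that $\vartheta^t\circ\pi\circ\vartheta^{-t}=\pi+O(|y|^2)$, and therefore
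\begin{equation}\label{eq:jets}
\pi_t(\xi,y)=\xi-tA(\xi)y+O(|y|^2),\qquad G_t=1+\ell+O(|y|^2).
\end{equation}

\subsubsection*{Step 3}
Set $F_t=G_t\,\pi_t^*\mu/\fg$. This function is jointly continuous in $t$ and $P\in\Gr$. It is jointly smooth when $t$ is small and $P$ is near $\tilde L$.

Write a plane near $\tilde L$ as $\{dy=Y\,d\xi\}$ at the point $(\xi,y)$, so that $\tilde L=\{y=0,\ Y=0\}$. By \eqref{eq:jets}, the differential of $\pi_t$ on this plane, in the coordinates $d\xi$, is
$$
\mathrm{id}-t\big(AY+(\p_\xi A)y\big)+O(|y|^2+|Y|^2).
$$
Taking the determinant and using \eqref{eq:jets} again, we find that
$$
F_t=F_0+t\,\Xi(\xi;y,Y)+O(|y|^2+|Y|^2),
$$
where $\Xi$ is linear in $(y,Y)$ and independent of $t$. Since $\rho_a$ is even, the function
$$
\fd_{a,1}/\fg-F_0=\int\rho_a(t)\,(F_t-F_0)\,dt
$$
vanishes along $\tilde L$ together with its differential. As $a\to0$, it tends to zero uniformly on $\Gr$, and in the $C^2$-norm on a fixed neighborhood of $\tilde L$. For small $a$ it is therefore bounded by $c\,\dist(\cdot,\tilde L)^2$ on all of $\Gr$. Combined with \eqref{eq:F0}, this gives $\fd_{a,1}\leq\fg$ over $\overline{\CU_r}$. Elsewhere $\fd_{a,1}=0$. \qed

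\section{Proof of Theorem \ref{thm:flat}}\label{sec:flat}

In this section we work in the monotone setting. The theorem reduces to the following statement about parity functions.

\begin{Proposition}\label{prop:parity}
Let $L_k$ and $L_k'$ be two subsequences of a $d_\gamma$-Cauchy sequence on which $\vol_U$ is bounded. In every box in $U$, the measure of the set $\{P_{L_k}\neq P_{L'_k}\}$ tends to zero.
\end{Proposition}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
By compactness, every subsequence of $L_k$ has a further subsequence converging in $U$ to a rectifiable cycle. By Proposition \ref{prop:parity} and Lemma \ref{lem:slices}, any two such limits coincide. Hence $L_k$ converges. To compare two equivalent Cauchy sequences, apply this to the sequence whose terms alternate between them. The last assertion is the case where one of the two is constant.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:any}]
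Let $d_\gamma(L_k,L)\to0$. We may assume that $\liminf\vol_U(L_k)$ is finite and, after passing to a subsequence, that it is a limit. By Theorem \ref{thm:flat}, $L_k\to L$ in $U$ in the flat topology. Now use the lower semi-continuity of mass.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:compl}]
Let $E(\hat L)$ be the flat limit of any sequence of bounded volume converging to $\hat L$. Only the assertion about supports needs an argument. Suppose that $\hat L$ is fixed by all Hamiltonian isotopies supported in some Darboux ball. Then so is $E(\hat L)$. In a smaller ball, the restriction of the Euclidean $n$-dimensional Hausdorff measure to $E(\hat L)$ is thus invariant under small translations. It is finite and singular with respect to the Lebesgue measure, and hence zero.
\end{proof}

It remains to prove Proposition \ref{prop:parity}. The volume bound will let us shift the actions of chosen groups of intersection points by a definite amount, without creating new intersections. The slope of the total bar length then detects the parity of each group.

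Suppose that the proposition fails in some box. Passing to subsequences, we find $c>0$ with the following property. For every $k$, the set of $x\in B$ for which
$$
Y_k(x):=\{t\in I\mid P_{L_k}(x,t)\neq P_{L'_k}(x,t)\}
$$
has measure at least $4c$ itself has measure at least $4c$. Put $Z_k=L_k\cup L'_k$ and $D_x=\{x\}\times\{|y|\leq R\}$.

\subsubsection*{Step 1: choice of disks}
Let $a_0>0$ be small. Call a radius $t\in\bar I$ \emph{blocked for $(k,x)$} if $Z_k$ contains a point $(x+\sigma y/|y|,\,y)$ with $|y|=t$ and $|\sigma|\leq a_0$. The blocked radii form a closed set. All pairs $(x,t)$ with $t$ blocked lie in the image of the map
$$
(x',y,\sigma)\mapsto\big(x'-\sigma y/|y|,\ |y|\big),
$$
where $|\sigma|\leq a_0$ and $(x',y)$ ranges over the part of $Z_k$ in a fixed compact subset of the chart on which $|y|\in\bar I$. The differential of this map is bounded, and so is the volume of that part of $Z_k$. By the area formula, these pairs form a set of measure $O(a_0)$, uniformly in $k$. Similarly, $\int_B|Z_k\cap D_x|\,dx$ is bounded uniformly in $k$.

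By Chebyshev's inequality and Sard's theorem, we can therefore fix $a_0$ and an integer $N$ so that, for each $k$, there is a set $X_k\subset B$ of measure at least $c$ whose points $x$ satisfy the following conditions:
\begin{itemize}
\item[(a)] $Y_k(x)$ has measure at least $4c$;
\item[(b)] $|Z_k\cap D_x|\leq N$;
\item[(c)] the radii blocked for $(k,x)$ have measure at most $c$;
\item[(d)] $D_x$ is transverse to $L_l$ and $L'_l$ for all $l$.
\end{itemize}
Let $m=2h+1$. The points of $B^m$ that lie in $X_k^m$ for infinitely many $k$ form a set of measure at least $c^m$. Passing to a subsequence, we thus obtain distinct points $x_1,\dots,x_m$ lying in every $X_k$.

There is $K\in\CL$ containing all the disks $D_{x_j}$. Indeed, any two Lagrangian embeddings of a disjoint union of $m$ closed disks into $M$ are isotopic through such embeddings: shrink the disks, move their centers, and use the connectedness of the space of Lagrangian frames. Since disks are simply connected, this isotopy is induced by an ambient Hamiltonian one. Apply this to $m$ small disks in some element of $\CL$. By (d), after a generic Hamiltonian perturbation fixing the disks $D_{x_j}$, we may also assume that $K$ is transverse to all $L_k$ and $L'_k$.

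Choose $a\in(0,a_0]$ so small that the sets $\{|x-x_j|\leq2a,\ |y|\leq\sup I\}$ lie in the chart, are pairwise disjoint, and meet $K$ only along $D_{x_j}$. Put
$$
b=c/(N+1),\qquad\delta=ab/2.
$$
Discarding finitely many terms and renumbering, we may assume that all $L_k$ and $L'_k$ are within $d_\gamma$-distance $\delta/2$ of $L_1$. Set $q=|L_1\cap K|$. None of $K$, $a$, $b$, $q$ depends on $k$.

\subsubsection*{Step 2: shifting the actions}
Fix $k$ and $j$. Call a radius \emph{free} if it is blocked neither for $(k,x_j)$ nor for $(1,x_j)$. By (a) and (c), the free radii in $Y_k(x_j)$ have measure at least $2c$. By (b), the values of $|y|$ on $Z_k\cap D_{x_j}$ cut $I$ into at most $N+1$ open intervals, and both parity functions are constant on each of them. Hence one of these intervals, $I_j$, lies in $Y_k(x_j)$, and its free radii form an open set of measure at least $2b$.

Choose a smooth function $u_j$ on $[0,\infty)$ which equals $b$ to the left of $I_j$ and 0 to the right of $I_j$, such that $|u_j'|\leq1$ and $u_j'$ is supported in the set of free radii in $I_j$. Set
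$$
H_j(x,y)=\kappa(x-x_j)\,u_j(|y|),
$$
where $\kappa=1$ near $\{|x|\leq a\}$ and $\kappa$ is supported in $\{|x|<2a\}$. The functions $H_j$ have disjoint supports. For $s\in[-a,a]^m$, let $K_s$ be the image of $K$ under the time-one map of $\sum s_jH_j$. It is obtained from $K$ by replacing each $D_{x_j}$ with the disk
$$
\big\{\big(x_j-s_ju_j'(|y|)\,y/|y|,\ y\big)\big\}.
$$
Only points at free radii move. Consequently, $K_s$ meets $L_k$, $L'_k$ and $L_1$ at the same points as $K$ does, and coincides with $K$ near these points.

At the points of $Z_k\cap K$ all $dH_j$ vanish. Call such a point \emph{$j$-inner} if it lies on $D_{x_j}$ and $|y|\leq\inf I_j$. Then $H_j=b$ at the $j$-inner points, and $H_j=0$ at the other points of $Z_k\cap K$. Since $I_j\subset Y_k(x_j)$, we have:
\begin{equation}\label{eq:mismatch}
\text{the numbers of $j$-inner points on $L_k$ and on $L'_k$ have different parity.}
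\end{equation}
Finally, $\beta_{q+1}(L_1,K_s)=0$ because $|L_1\cap K_s|=q$. By \eqref{eq:stab},
\begin{equation}\label{eq:short}
\beta_{q+1}(L_k,K_s)\leq\delta\quad\text{and}\quad\beta_{q+1}(L'_k,K_s)\leq\delta\qquad\text{for all } s\in[-a,a]^m.
\end{equation}

\subsubsection*{Step 3: the short bars contribute a constant}
Keep $k$ fixed. Write $\beta_l(s)=\beta_l(L_k,K_s)$ and $\Sigma_i(s)=\sum_{l>i}\beta_l(s)$. Apply Lemma \ref{lem:trick} at each point of the cube. Together with \eqref{eq:minors}, it shows that $\Sigma_i$ is locally the minimum of finitely many affine functions with gradients in $b\Z^m$. So every $\Sigma_i$ is concave and piecewise affine on $[-a,a]^m$.

We claim that $\Sigma_q$ is constant on the smaller cube $[-a/2,a/2]^m$. Restrict all functions to a segment parallel to a coordinate axis, with parameter $\sigma\in[-a,a]$. Let $e_i(\sigma)\in b\Z$ be the right derivative of $\Sigma_i$. It is non-increasing in $\sigma$, and it vanishes identically for large $i$.

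Suppose that $e_q(\sigma_1)>0$. For $\sigma\in[-a,\sigma_1]$, let $i(\sigma)\geq q$ be the largest index $i$ with $e_i(\sigma)>0$. The function $i(\sigma)$ is non-increasing. For $i=i(\sigma)$, the right derivative of $\beta_{i+1}=\Sigma_i-\Sigma_{i+1}$ at $\sigma$ is at least $b$. Thus the function
$$
\sigma\mapsto\beta_{i(\sigma)+1}(\sigma)
$$
grows at rate at least $b$ between the finitely many jumps of $i(\sigma)$. It cannot decrease at a jump, since $\beta_l$ is non-increasing in $l$. By \eqref{eq:short}, it takes values in $[0,\delta]$. Hence $b(\sigma_1+a)\leq\delta$, that is, $\sigma_1\leq-a/2$.

This shows that $\Sigma_q$ is non-increasing on $[-a/2,a]$. The same argument with $\sigma$ replaced by $-\sigma$ shows that it is non-decreasing on $[-a,a/2]$. The claim follows, and it holds equally for $L'_k$.

\subsubsection*{Step 4: slopes and parity}
Consider the total bar lengths
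$$
S_k(s)=\sum_l\beta_l(L_k,K_s),\qquad S'_k(s)=\sum_l\beta_l(L'_k,K_s)
$$
on the smaller cube; here the family $K_s$ depends on $k$. By Step 3 and \eqref{eq:stab}, the function $S_k-S_k'$ differs from a constant by at most $2q\,d_\gamma(L_k,L_k')$, which tends to zero.

Let $s$ be a point where $S_k$ is differentiable. By Lemma \ref{lem:disjoint}, the minimum in \eqref{eq:minors} with $i=0$ for the pair $(L_k,K_s)$ is attained at disjoint sets $\CI$ and $\CJ$. By Lemma \ref{lem:trick}, the valuation of this minor is an affine function of the parameter, which lies above $S_k$ near $s$ and touches it at $s$. Therefore,
\begin{equation}\label{eq:slope}
\frac{\p S_k}{\p s_j}(s)=\pm b\,\Big(\big|\{j\text{-inner points in }\CI\}\big|-\big|\{j\text{-inner points in }\CJ\}\big|\Big).
\end{equation}
Exactly $h$ points of $L_k\cap K$ lie outside $\CI\cup\CJ$. Hence, for all but at most $h$ indices $j$, the integer $b^{-1}\p S_k/\p s_j$ has the same parity as the number of $j$-inner points on $L_k$. The same holds for $S'_k$ and $L_k'$. Since $m=2h+1$, it follows from \eqref{eq:mismatch} that
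\begin{equation}\label{eq:differ}
\nabla S_k(s)\neq\nabla S'_k(s)\quad\text{wherever both gradients exist.}
\end{equation}

On the other hand, by (b) and \eqref{eq:slope}, the partial derivatives of $S_k$ and $S'_k$ are bounded by $Nb$. Along a subsequence, the concave functions $S_k-S_k(0)$ and $S'_k-S'_k(0)$ thus converge uniformly, and they have the same concave limit. Choose an interior point of the smaller cube at which this limit and all $S_k$, $S_k'$ are differentiable. At this point both sequences of gradients converge to the gradient of the limit \cite[Thm.~24.5]{Ro}. They lie in the discrete set $b\Z^m$, so they coincide for large $k$. This contradicts \eqref{eq:differ} and proves Proposition \ref{prop:parity}. \qed

\end{document}
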